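\documentclass[oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,bm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{uconj}{Universality Conjecture}
\newtheorem*{thmA}{Failure of Universality}
\newtheorem*{thmB}{Failure of Thurston Rigidity}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\title[Non-Universality for Multimodal Maps]{Non-Universality for Multimodal Maps of Real Critical Order}
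\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{multimodal map of type $n$} is a composition of $n$ unimodal maps. We take all the factors to have a symmetric critical point of the same real order $\ell>1$. For $\ell=2$, such maps are rigid in two ways: a critically finite composition of the maps $a-|x|^\ell$ is determined by its combinatorics, and so is the small-scale geometry of an infinitely renormalizable map of bounded type.

We prove that both statements are false for every $\ell\in(1,4/3]$ and a suitable $n$. A single stationary combinatorial class contains uncountably many maps with pairwise non-smoothly conjugate attractors, and at least two fixed points of renormalization. There is also no bound on the number of superattracting parameters with a given combinatorics. One step of the proof adapts a count with dynamical vectors that Drach, Staresinic and van Strien introduced for interval translation maps.
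\end{abstract}

\maketitle

\section{Introduction}

\emph{Multimodal maps of type $n$} are the maps obtained by renormalizing an interval map with several turning points. We fix a real number $\ell>1$, the \emph{critical order}. A map $f$ of type $n$ is given by:
\begin{itemize}
\item real \emph{parameters} $a_0,\dots,a_{n-1}$, and
\item increasing \emph{diffeomorphisms} $\phi_0,\dots,\phi_{n-1}$ with $\phi_j(0)=0$ and $\phi_j'(0)=1$.
\end{itemize}
These data define $n$ unimodal factors and their composition:
\begin{equation}\label{eq:form}
f_j(x)=\phi_j\bigl(a_j-|x|^\ell\bigr),\qquad F=f_{n-1}\circ\dots\circ f_0 .
\end{equation}
We let $f$ act on $n$ cyclically ordered copies of the line, with $f_j$ mapping the $j$-th copy to the next. It then has one critical point in each copy. The maps with all $\phi_j=\id$ form the \emph{standard family}. For $n=1$ this is the family $a-|x|^\ell$.

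The map $f$ is \emph{renormalizable} if its critical points lie in a periodic cycle of small intervals. The rescaled first return map to the $n$ critical intervals is the \emph{renormalization} $\RR f$, which again has type $n$. If this can be repeated indefinitely, the cycles shrink to the \emph{attractor} of $f$. The combinatorics is \emph{bounded} if the successive relative periods are bounded, and \emph{stationary} if it is the same at every step.

Feigenbaum \cite{Fe} and Coullet and Tresser \cite{CT} predicted that the fine geometry of the attractor depends only on the combinatorics and the critical order. MacKay and van Zeijts \cite{MZ} extended this picture to more than one turning point. We state the prediction for all $n$ and $\ell$ at once.

\begin{uconj}
If two infinitely renormalizable maps of type $n$ and critical order $\ell>1$ have the same bounded combinatorics, then their renormalizations converge to each other, and their attractors are smoothly conjugate.
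\end{uconj}

For $n=1$ and even $\ell$, this is a theorem of Sullivan \cite{Su} and McMullen \cite{Mc}; see also \cite{Ly,AL}. For arbitrary $n$ and $\ell=2$, it was proved for analytic maps by Smania \cite{Sm1,Sm2}. These proofs use holomorphic extensions, which are not available for other exponents. For non-integer $\ell$ and $n=1$, Martens \cite{Ma} constructed periodic points of renormalization of every combinatorial type. Perturbative results are known for period doubling with $\ell$ near $1$ \cite{CEL}, and for bounded type with $\ell$ near an even integer \cite{GY}. Universality is known to break down for Lorenz maps \cite{MW} and for critical points with different orders on the two sides \cite{KvS}. We know of no counterexample in the literature among continuous interval maps with symmetric critical points and bounded combinatorics.

There is a parallel question about finite combinatorics. For even $\ell$, Thurston's theorem \cite{DH} shows that a critically finite map of the standard family is determined by its kneading sequences. This is the source of the monotonicity of entropy in the quadratic family \cite{MT,Ts}. The extension to real exponents is an old problem, studied by Levin, Shen and van Strien \cite{LSvS}. For $n=1$, a positive answer is announced in the recent preprints \cite{BR,Mon}. We show that for general $n$ both questions have a negative answer.

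Our proof of Proposition~\ref{prop:indep} adapts a count from the work of Drach, Staresinic and van Strien \cite{DSvS} on piecewise translations. They record each critical connection by a \emph{dynamical vector}, which counts the visits of an orbit segment to the pieces of the map. A linear relation between these vectors is a system of weights on orbit segments. When the weights are counted before and after one iterate, only the ends of the segments contribute. It follows that the only relations are those forced by intervals that return to themselves. Where there is no relation, the first return map can be perturbed in any prescribed way.

Our argument parallels both halves of this scheme. First, we begin with a combinatorics that has two invariant intervals, so that there is a forced relation when $\ell=1$. For $\ell>1$, the same count reduces all possible relations to a single multiplier. It turns out that this multiplier can exceed $1$ in modulus, which never happens for polynomials. This leads to our main technical result, Theorem~\ref{thm:main}: there are two different critically finite maps with the same combinatorics, each with independent dynamical vectors. Second, independence lets us prescribe the first return map near either of them. In particular, we can make it close to either of the two maps again, and repeat this choice at every scale.

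\begin{thmA}
For every $\ell\in(1,4/3]$ there are $n\ge2$ and a combinatorics $\Gamma$ with the following properties.
\begin{enumerate}
\item The standard family of type $n$ contains an uncountable set $\mathcal S$ of infinitely renormalizable maps with stationary combinatorics $\Gamma$. For each of them, all critical points of $F$ have order exactly $\ell$.
\item The attractors of any two distinct maps in $\mathcal S$ are conjugate by an order-preserving homeomorphism that matches the critical points. This homeomorphism has no finite non-zero derivative at the critical point $0$ of $F$, and the renormalizations of the two maps do not converge to each other.
\item Renormalization with combinatorics $\Gamma$ has at least two fixed points.
\end{enumerate}
\end{thmA}

Stopping the construction after finitely many scales gives the second result.

\begin{thmB}
For the same $\ell$ and $n$, and for every $m\ge1$, the standard family contains at least $2^m$ maps that have the same kneading sequences and whose critical points all lie on one periodic orbit.
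\end{thmB}

The maps $F$ in the standard family are $C^1$, and away from their critical points they are analytic with negative Schwarzian derivative. So these properties, together with symmetry, cannot be enough for a real-variable proof of universality or of Thurston rigidity in every modality. Our results say nothing about $n=1$ or about $\ell>4/3$, and we make no attempt to minimise $n$.

Section~\ref{sec:prelim} collects definitions and two elementary lemmas. In Section~\ref{sec:vectors} we define the dynamical vectors, state Theorem~\ref{thm:main}, and deduce the two results above. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}, beginning with an overview.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Indices $j$ are taken modulo $n$. The phase space is the disjoint union of $n$ copies $X_j$ of $\R$, called \emph{fibres}, and $f$ equals $f_j\colon X_j\to X_{j+1}$ on $X_j$. The origin of $X_j$ is the critical point $c_j$. For a standard map, the critical value $f(c_j)$ is the point $a_j\in X_{j+1}$. The \emph{itinerary} of a forward or backward orbit is the sequence of signs of its points. The \emph{kneading sequences} are the itineraries of the critical values.

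Fix a large $M$. For $0<\eta\le1$, let $\DD_\eta$ be the set of tuples $\phi=(\phi_j)$ of increasing $C^1$ maps on $[-M,M]$ such that $\phi_j(0)=0$, $\phi_j'(0)=1$, and $\log\phi_j'$ is $\eta$-Lipschitz. In the coordinates $\log\phi_j'$, with the uniform norm, $\DD_\eta$ is compact and convex. It shrinks to $\id$ in the $C^1$ topology as $\eta\to0$. We write $f=(a,\phi)$ for the map \eqref{eq:form}, defined wherever the formula makes sense. We only use maps close to finitely many standard maps. We take $M$ so large that their domains contain a neighbourhood of every bounded orbit of these standard maps.

A \emph{frame} is a triple $(\alpha,\beta,\gamma)$ of points in one fibre, with $\beta$ strictly between $\alpha$ and $\gamma$. Its \emph{shape} is the affine invariant
\[
\tau=\frac{|\gamma-\beta|}{|\gamma-\alpha|}\in(0,1).
\]
We write $[x,y]$ for the interval with endpoints $x$ and $y$, in either order.

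\subsection{Cycles and invariant intervals}

\begin{definition}
A \emph{cycle} of $f$ consists of closed intervals $J_j\subset X_j$ centred at $c_j$, and integers $t_j\ge1$ not all equal to $1$, such that
\[
f^{t_j}(J_j)\subset J_{j+1},\qquad f^t(J_j)\cap\bigcup_i J_i=\emptyset\quad\text{for }0<t<t_j .
\]
The \emph{intervals of the cycle} are the $f^t(J_j)$ with $0\le t<t_j$. The \emph{combinatorics} of the cycle consists of the numbers $t_j$ and the signs of the intervals with $t>0$. If, for some numbers $s_j\ne0$, the maps
\begin{equation}\label{eq:R}
(\RR f)_{j-1}(x)=s_{j+1}^{-1}f^{t_j}(s_jx)
\end{equation}
have the form \eqref{eq:form}, we call $\RR f$ the \emph{renormalization} of $f$.
\end{definition}

The return map has no preferred fibre, so the shift of the index in \eqref{eq:R} is only a choice of labels. It will be used to rule out orbits joining two critical points.

\begin{lemma}\label{lem:order}
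The intervals of a cycle are pairwise disjoint. Their order in each fibre is determined by the combinatorics.
\end{lemma}

\begin{proof}
Take two of them in the same fibre, with different labels $(j,t)$. Iterate both until the first time, possibly $0$, at which one lies in some $J_i$. The other cannot lie in $J_i$ at that time, since the labels would then agree. So it is disjoint from $J_i$, and the original intervals are disjoint.

To find their order, stop earlier if the two images have opposite signs. At the stopping time, the order of the images is read from the signs. At each previous step, $f$ is monotone on their convex hull, with an orientation given by their common sign.
\end{proof}

\begin{lemma}\label{lem:trap}
Let $f$ be a standard map all of whose critical points land on a fixed point $\beta$ of $F$. Suppose that $\beta$ lies strictly between two points with bounded orbits. Then there are closed intervals $I_j$ centred at $c_j$ with $f(I_j)\subset\operatorname{int}I_{j+1}$.
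\end{lemma}

\begin{proof}
The points of $X_j$ with bounded orbits form a compact symmetric set. Let $b_j$ be its maximum. Then $|a_j|\le b_{j+1}$, so $-b_{j+1}$ has a preimage, and hence $f_j(\pm b_j)=-b_{j+1}$. As $|\beta|<b_0$, no critical orbit meets the points $\pm b_j$. Thus $b_j>0$ and $|a_j|<b_{j+1}$.

Let $x_0\ge0$ be the largest critical point of $F$ below $b_0$. On $[x_0,b_0]$, the map $-F$ is the composition of the increasing, strictly convex maps $x\mapsto x^\ell-a_j$, and it fixes $b_0$. If its derivative at $b_0$ were at most $1$, we would have $x<-F(x)<b_0$ on $[x_0,b_0)$. Then $|F^i(x_0)|\to b_0$, which is impossible because $x_0$ lands on $\beta$.

Hence $-F(r_0)<r_0$ for $r_0$ slightly below $b_0$. Put $r_{j+1}=r_j^\ell-a_j+\eps$ for $0\le j\le n-2$. If $r_0$ is close to $b_0$ and $\eps>0$ is small, the intervals $I_j=[-r_j,r_j]$ are as required.
\end{proof}

\section{Dynamical Vectors and Return Maps}\label{sec:vectors}

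\subsection{Critical relations and perturbations}

For a standard map, we call the index $j$ \emph{linked} if $a_j=0$, that is, if $f(c_j)=c_{j+1}$. Otherwise we call it \emph{free}.

\begin{definition}
A standard map is \emph{anchored} at a repelling fixed point $\beta$ of $F$ if it has a free index and, for every free $j$, the orbit of $a_j$ avoids the critical points and lands on $\beta$. It is \emph{accessible} if, in addition, for every free $j$ the point $c_{j+1}$ has a backward orbit that contains no further critical point and converges to the orbit of $\beta$.
\end{definition}

Let $f^*=(a^*,\id)$ be anchored. For $f=(a,\phi)$ close to $f^*$, the fixed point has a continuation $\beta(f)$. For free $j$, let $\zeta_j(f)\in X_{j+1}$ be the preimage of $\beta(f)$ that continues $a_j^*$. For linked $j$, put $\zeta_j(f)=0$. Here and below, `free' and `linked' refer to $f^*$. The number
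\[
\Xi_j(f)=a_j-\phi_j^{-1}\bigl(\zeta_j(f)\bigr)
\]
measures by how much the $j$-th critical relation is broken. By the implicit function theorem, $\Xi=(\Xi_j)$ is differentiable in $a$, and both $\Xi$ and $D_a\Xi$ are continuous in $(a,\phi)$.

\subsection{Dynamical vectors and the main technical theorem}

Let $(\bm e_j)$ be the canonical basis of $\R^n$, indexed modulo $n$.

\begin{definition}[Dynamical vectors]
For an anchored map $f$, put
\[
C_j=\sum_{t\ge0}\frac{\bm e_{j+t}}{Df^t(a_j)}\quad\text{if $j$ is free},\qquad C_j=\bm e_j\quad\text{if $j$ is linked}.
\]
\end{definition}

The series converges because $\beta$ is repelling. The $i$-th coordinate of $C_j$ counts the visits of the critical orbit to $X_{i+1}$. These vectors play the role of the critical connection vectors of \cite{DSvS}. The weights $1/Df^t$ are the usual ones for smooth maps \cite{Ts,LSvS}.

\begin{lemma}\label{lem:rows}
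At an anchored map, the rows of $D_a\Xi$ are the vectors $C_j$.
\end{lemma}

\begin{proof}
This is clear for linked $j$. For free $j$, let $x_t=f^t(\zeta_j(f))$, and denote derivatives in the parameter by dots. Then $\dot x_{t+1}=Df(x_t)\dot x_t+\dot a_{j+t+1}$. The sequence $\dot x_t$ is eventually periodic, hence bounded. Dividing by $Df^{t+1}(x_0)$ and summing over $t$ gives $\dot x_0=-\sum_{t\ge1}\dot a_{j+t}/Df^t(x_0)$.
\end{proof}

To every map $f$ of type $n\ge2$ we associate three points of its critical orbits in $X_0$:
\begin{equation}\label{eq:P}
P(f)=\bigl(f^2(c_{n-2}),\ f^{n+1}(c_{n-1}),\ f(c_{n-1})\bigr).
\end{equation}

\begin{theorem}[Two Transversal Maps with the Same Combinatorics]\label{thm:main}
For every $\ell\in(1,4/3]$ there are $n\ge2$ and standard maps $f^-$, $f^+$ of type $n$ such that:
\begin{enumerate}
\item both maps are anchored and accessible;
\item they have the same linked indices, and their critical orbits and the backward orbits in the definition of accessibility have the same itineraries;
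\item $P(f^-)$ and $P(f^+)$ are frames of different shapes, whose middle points are the anchors;
\item for each of the two maps, the vectors $C_0,\dots,C_{n-1}$ are linearly independent.
\end{enumerate}
\end{theorem}

\begin{question}
For which $\ell\in(4/3,2)$ does Theorem~\ref{thm:main} hold? Can one take $n=2$ for some $\ell$?
\end{question}

\subsection{Two consequences of Theorem \ref{thm:main}}

Write $f^\pm=(a^\pm,\id)$, and let $I_j^\pm$ be the intervals given by Lemma~\ref{lem:trap}. Choose disjoint closed balls $B^\pm$ around $a^\pm$ and a number $\eta>0$, and set
\[
\UU^\pm=B^\pm\times\DD_\eta,\qquad \UU=\UU^-\cup\UU^+ .
\]
We take the balls and $\eta$ so small that $\Xi$ is defined on $\UU$, and that $f(I_j^\pm)\subset I_{j+1}^\pm$ for $f\in\UU^\pm$. By (3), we may also assume that $P(f)$ is a frame for all $f\in\UU$, and that its shapes over $\UU^-$ and over $\UU^+$ form disjoint compact sets.

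The next lemma corresponds to the perturbation lemma for first return maps in \cite{DSvS}. The rescaling near a preperiodic critical orbit in its proof is classical; compare \cite{EE,Mc2}.

\begin{lemma}[Perturbation of the return map]\label{lem:pert}
The balls $B^\pm$ and the number $\eta$ can be chosen so that the following holds.
\begin{enumerate}[label=(\alph*)]
\item There are $\eps>0$ and continuous maps $\bm a^\pm\colon[-\eps,\eps]^n\times\DD_\eta\to B^\pm$ with $\Xi(\bm a^\pm(\xi,\phi),\phi)=\xi$.
\item For every $\delta>0$ there are a combinatorics $\Gamma$, continuous functions $e_j,s_j\colon\UU\to[-\delta,\delta]$ with $s_j\neq0$, and a continuous map $\bar\phi\colon\UU\to\DD_\eta$ with the following property. If $f\in\UU$ and $\bar a\in B^-\cup B^+\cup\{0\}$ satisfy
\begin{equation}\label{eq:match}
\Xi_j(f)=e_j(f)+|s_j(f)|^\ell\,\bar a_{j-1}\quad\text{for all }j,
\end{equation}
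then $f$ has a cycle with combinatorics $\Gamma$, and $\RR f=(\bar a,\bar\phi(f))$ with scaling factors $s_j(f)$. The signs of the $s_j$ depend only on $\Gamma$.
\item There is $C\ge1$, independent of $\delta$, such that $|Df^{t_j-t}|\ge1/C$ on $f^t(J_j)$ for $0<t<t_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rows} and Theorem~\ref{thm:main}(4), $D_a\Xi$ is invertible at $f^\pm$. So, for any choice of small balls and all sufficiently small $\eta$, part (a) is the implicit function theorem with the continuous parameter $\phi$.

We turn to (b) and (c). Let $\chi$ be the local inverse of $F$ at the anchor. Choose a closed interval $V$ around the anchor with $\chi(V)\subset\operatorname{int}V$ and $|\chi'|<\theta<1$ on $V$. For free $j$, define two inverse branches of iterates of $f$:
\begin{itemize}
\item $\nu_j\colon[-r,r]\subset X_{j+1}\to V$ follows the given backward orbit of $c_{j+1}$;
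\item $\lambda_j\colon V\to X_{j+1}$ follows the orbit of the $j$-th critical value backwards, so that $\lambda_j(\beta(f))=\zeta_j(f)$.
\end{itemize}
We use the same numbers of steps for $f^-$ and $f^+$. If $V$, $r$, the balls and $\eta$ are small, these branches exist for all $f\in\UU$, and the properties of $\chi$ persist. For a large integer $N$, put
\[
\psi_j=\lambda_j\circ\chi^N\circ\nu_j\quad(j\text{ free}),\qquad \psi_j=\id\quad(j\text{ linked}).
\]
Then $\psi_j$ inverts an iterate $f^{t_j-1}$. By Theorem~\ref{thm:main}(2), the numbers $t_j$ and the signs along these branches do not depend on $f\in\UU$. They define $\Gamma$.

The successive preimages of $[-r,r]$ stay at a distance from the critical points that is bounded below, independently of $N$ and $f$. The derivatives of the partial compositions decay geometrically. This gives (c). It also shows that, for $G_j=\phi_j^{-1}\circ\psi_j$, the function $\log|G_j'|$ is Lipschitz, uniformly in $N$ and $f$. Put
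\[
d_j=G_j'(0),\qquad e_j=G_j(0)-\phi_j^{-1}(\zeta_j(f)).
\]
For free $j$, both numbers are $O(\theta^N)$. For linked $j$, we have $d_j=1$ and $e_j=0$. Define $s_j$ by the equations $|s_j|^\ell=d_js_{j+1}$. Thus $s_{j+1}$ has the sign of $d_j$, and
\[
\log|s_j|=\sum_{i\ge0}\ell^{-i-1}\log|d_{j+i}|.
\]
Since a free index exists, every $s_j$ tends to $0$ uniformly as $N\to\infty$. For large $N$, the maps
\[
\bar\phi_{j-1}(y)=s_{j+1}^{-1}G_j^{-1}\bigl(G_j(0)+d_js_{j+1}y\bigr)
\]
are therefore defined on $[-M,M]$. They fix $0$ with derivative $1$, and $\log\bar\phi_{j-1}'$ has Lipschitz constant $O(|s_{j+1}|)$. Fix $N$ so large that $\bar\phi\in\DD_\eta$ and $|e_j|,|s_j|\le\delta$. All these objects depend continuously on $f$.

Now assume \eqref{eq:match}, which says that $a_j=G_j(0)+|s_j|^\ell\bar a_{j-1}$. With $\bar f=(\bar a,\bar\phi)$ we obtain
\[
f_j(s_jx)=\phi_j\bigl(G_j(0)+d_js_{j+1}(\bar a_{j-1}-|x|^\ell)\bigr)=\psi_j\bigl(s_{j+1}\bar f_{j-1}(x)\bigr).
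\]
The map $\bar f$ has symmetric intervals $I_j$ with $\bar f(I_j)\subset I_{j+1}$. We take $I_j=I_j^\pm$ if $\bar a\in B^\pm$, and small intervals if $\bar a=0$. Put $J_j=s_jI_{j-1}$, so that $f(J_j)\subset\psi_j(J_{j+1})$. For large $N$, the $J_j$ are too short to meet the intermediate iterates. Hence they form a cycle, and $\RR f=\bar f$.
\end{proof}

Fix $\delta<1/(2C)$ so small that the right-hand side of \eqref{eq:match} always lies in $[-\eps,\eps]$. This fixes $\Gamma$. Note that $f$ determines $\bar a$ in \eqref{eq:match}, so $\RR$ is a well-defined map on a subset of $\UU$. We now produce orbits of $\RR$ by a topological fixed point argument, in the spirit of \cite{Ma}.

\begin{proposition}\label{prop:orbits}
For every sequence $\kappa=(\kappa_m)_{m\ge0}$ of signs, there is a standard map $f$ with $\RR^mf\in\UU^{\kappa_m}$ for all $m$. For every finite sequence $\kappa_0,\dots,\kappa_{m-1}$, there is a standard map $f$ with $\RR^if\in\UU^{\kappa_i}$ for $i<m$, such that all the parameters of $\RR^mf$ vanish. Each of $\UU^-$ and $\UU^+$ contains a fixed point of $\RR$.
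\end{proposition}

\begin{proof}
Let $Q$ be the product over $m\ge0$ of copies of $[-\eps,\eps]^n\times\DD_\eta$. It is a compact convex subset of a locally convex space. A point $(\xi^{(m)},\phi^{(m)})_m$ of $Q$ determines parameters $a^{(m)}=\bm a^{\kappa_m}(\xi^{(m)},\phi^{(m)})$ and maps $f^{(m)}=(a^{(m)},\phi^{(m)})\in\UU^{\kappa_m}$. Define a continuous self-map of $Q$ by the replacements
\[
\xi_j^{(m)}\mapsto e_j(f^{(m)})+|s_j(f^{(m)})|^\ell a^{(m+1)}_{j-1},\qquad
\phi^{(0)}\mapsto\id,\qquad \phi^{(m+1)}\mapsto\bar\phi(f^{(m)}).
\]
It has a fixed point by the Schauder--Tychonoff theorem. At that point $f^{(0)}$ is standard, and $\RR f^{(m)}=f^{(m+1)}$ by Lemma~\ref{lem:pert}.

For the second claim, use $m$ factors and put $a^{(m)}=0$. For the third, use one factor, with the replacements $\xi_j\mapsto e_j(f)+|s_j(f)|^\ell a_{j-1}$ and $\phi\mapsto\bar\phi(f)$.
\end{proof}

\begin{proof}[Proof of the Failure of Universality]
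Part (3) is contained in Proposition~\ref{prop:orbits}. Choose uncountably many sequences $\kappa$ such that any two differ at infinitely many multiples of $n$. Let $\mathcal S$ consist of one standard map for each of them.

For $f\in\mathcal S$, the cycle of $\RR^{m-1}f$ gives a cycle of $f$, which we call the cycle of level $m$. Its combinatorics depends only on $\Gamma$ and $m$. Its return times satisfy
\[
t_j^{(m)}=t_j+t_{j+1}+\dots+t_{j+T-1}\ge T+t_j-1,\qquad\text{where }T=t^{(m-1)}_{j-1}.
\]
Hence $t_j^{(m)}\ge1+\sum_{i<m}(t_{j-i}-1)\to\infty$ for every $j$. So no critical point is ever mapped to a critical point, and all critical points of $F$ have order $\ell$. This proves (1).

Let $\Delta_m(f)$ be the greatest length of an interval of level $m$. An interval of level $m$ inside $J_j$ is a copy, scaled by $s_j$, of an interval of level $m-1$ of $\RR f$. Every other interval of level $m$ is mapped into one of these with derivative at least $1/C$. Thus $\Delta_m(f)\le C\delta\,\Delta_{m-1}(\RR f)$, and $\Delta_m(f)\to0$. The attractor is the intersection over $m$ of the unions of the intervals of level $m$. By Lemma~\ref{lem:order}, matching the intervals with equal labels defines an order-preserving conjugacy $h$ between the attractors of any $f,g\in\mathcal S$. It sends each $c_j$ to $c_j$.

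Suppose that $f\ne g$, and let $m$ run through the multiples of $n$ at which their sequences differ. The shapes of $P(\RR^mf)$ and $P(\RR^mg)$ differ by a definite amount. So the renormalizations do not approach each other, under any affine normalisation.

Since $n$ divides $m$, the fibre $X_0$ of $\RR^mf$ lies in the fibre $X_0$ of $f$, scaled by a factor $\lambda_m\to0$. The frame $\lambda_mP(\RR^mf)$ consists of points on the critical orbits of $f$, and $h$ maps it to the corresponding frame of $g$. Its points are $O(|\lambda_m|)$, and its length is at least a constant multiple of $|\lambda_m|$. If $h(x)=dx+o(x)$ at $c_0$ with $d\ne0$, the difference of the two shapes would tend to $0$. This contradiction proves (2).
\end{proof}

\begin{proof}[Proof of the Failure of Thurston Rigidity]
Apply the second claim of Proposition~\ref{prop:orbits} to the $2^m$ sequences of length $m$. The resulting maps are distinct, because $\UU^-$ and $\UU^+$ are disjoint. For each of them, $\RR^mf$ sends every critical point to the next one. So the critical points of $f$ lie on one periodic orbit. Its itinerary is given by the combinatorics of level $m$, which depends only on $\Gamma$ and $m$.
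\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Overview of the proof}

As in Thurston's algorithm, we look for critically finite maps as fixed points of a pull-back. We pull back only a frame, so the problem reduces to a map of one variable, the shape. We need two fixed shapes with multipliers different from $1$.

The basic move, called $A$, has two parts. It first unfolds a frame with gaps $x,y$ into the symmetric pattern $x,y,y,x$. It then takes a root of high order at one end, and keeps the gaps $yy$ and the far $x$. When all exponents equal $1$, this replaces $(x,y)$ by $(2y,x)$, so two moves double both gaps and every shape is fixed. The two gaps are then invariant intervals, and they force a relation of the kind found in \cite{DSvS}. For $\ell>1$, the unfolding contracts the shape and the root expands it. If $\ell\le4/3$, the root wins, and long runs of the move $A$ drive the shape to one of two values.

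The critical points of the roots lie outside the frames, so they are not accessible. To repair this we carry a fourth point beyond all of them, and use it to enlarge the frame at the end of the run. This displaces the two limiting shapes. A suitable word in two simpler moves brings each of them back to its own basin.

Subsection~\ref{subsec:frames} defines the moves, and Subsection~\ref{subsec:weights} determines the linear relations between the dynamical vectors. Subsection~\ref{subsec:shapes} studies the action on shapes, and Subsection~\ref{subsec:end} concludes.

\subsection{Pulling back frames}\label{subsec:frames}

Suppose that some points $y\in X_{j+1}$ lie to the left of a point $v$. To \emph{pull back at $v$} means to set $a_j=v$ and pass to the preimages $\pm\hat y\in X_j$, where
\[
\hat y=\varepsilon_j(v-y)^{1/\ell},\qquad\varepsilon_j\in\{-1,1\}.
\]
In what follows, the points to be pulled back next always lie on one side of the next value of $v$. We choose $\varepsilon_j$ so that this is the left side. This choice does not depend on the shape.

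Fix an integer $k\ge2$. For a frame $(\alpha,\beta,\gamma)$ of shape $\tau$, write
\[
p=\ell^{-k},\qquad\sigma=\tau^{1/\ell},\qquad w=\frac{1+\sigma}2 .
\]
We use three moves, and denote each move and its action on shapes by the same letter.

\smallskip
\emph{Move $U$.} Pull back at $\gamma$, and take the frame $(\hat\alpha,\hat\beta,-\hat\beta)$. The new shape is $U(\tau)=2\sigma/(1+\sigma)$.

\smallskip
\emph{Move $D$.} Pull back at $\alpha$, and take the frame $(-\hat\beta,\hat\beta,\hat\gamma)$. The new shape is $D(\tau)=1-U(1-\tau)$.

\smallskip
\emph{Move $A$.} This move acts on a frame together with an \emph{outer point} $\omega$ such that $\alpha\in[\omega,\gamma]$. Put $u=\log(|\gamma-\omega|/|\gamma-\alpha|)\ge0$. First pull back at $\gamma$, and keep the points $-\hat\beta,\hat\beta,\hat\alpha,\hat\omega$. Pull these back at $-\hat\alpha$, and then $k-1$ more times at $0$, always by the branch $y\mapsto\hat y$. Up to a common factor, the four points become
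\[
(1-w)^p,\qquad w^p,\qquad1,\qquad q(u):=\Bigl(\frac{1+e^{u/\ell}}2\Bigr)^p .
\]
The first three form the new frame. The new outer point is the \emph{negative} of the fourth. Thus $(\tau,u)$ is replaced by
\begin{equation}\label{eq:A}
A(\tau)=\frac{1-w^p}{1-(1-w)^p},\qquad S(\tau,u)=\log\frac{1+q(u)}{1-(1-w)^p}.
\end{equation}

Now let $m\ge1$, and let $W$ be a word in $U$ and $D$ that contains both letters. Start with a frame $P=(\alpha,\beta,\gamma)$ in $X_0$, with $\alpha<\beta<\gamma$ and $\omega=\alpha$, and proceed as follows:
\begin{enumerate}
\item apply the move $A$ a total of $2m$ times;
\item replace the resulting frame $(\alpha,\beta,\gamma)$ by $(\omega,\beta,\gamma)$, which has shape $\tau e^{-u}$;
\item apply the moves of $W$.
\end{enumerate}
There are $n=2m(k+1)+|W|$ pull-backs. They define $a_{n-1},\dots,a_0$ in this order, and end with an increasing frame $\widehat\Theta(P)$ in $X_0$. Its shape is a smooth function $\Theta(\tau)$ of the shape of $P$.

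\begin{lemma}\label{lem:realise}
If $\Theta(\tau)=\tau$, then $\widehat\Theta$ fixes a frame $P=(\alpha,\beta,\gamma)$ of shape $\tau$. The corresponding standard map $f$ is anchored at $\beta$ and accessible, and $P(f)=P$. The orbits of the critical values meet $X_0$ only in $P$. The linked indices, and the itineraries in Theorem~\ref{thm:main}(2), do not depend on $\tau$.
\end{lemma}

\begin{proof}
The map $\widehat\Theta$ is invariant under translations and homogeneous of degree $\ell^{-n}\ne1$. So some frame $P'$ of shape $\tau$ has the same length as its image. Then $P=\widehat\Theta(P')$ is a translate of $P'$, and is fixed.

\emph{Critical orbits.} Each point we keep is a preimage of a point different from the critical value, so it is non-zero. Hence the linked indices come exactly from the pull-backs at $0$. Every other critical value is an iterated preimage of a point of $P$, through non-critical points.

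In each move, the new middle point is a preimage of the old one. The new first point is a preimage of the old first point in $U$, and of the old middle point in $D$. The same holds for the last point with $U$ and $D$ exchanged. Since both letters occur in $W$, we get $F(\alpha)=F(\beta)=F(\gamma)=\beta$. The first move gives $a_{n-1}=\gamma$ and $a_{n-2}=-\hat\alpha$, so $P(f)=P$.

\emph{The fixed point.} Let $\chi$ be the composition of the $n$ branches $y\mapsto\hat y$. In each move, these branches send the interval spanned by the frame into the interval spanned by the next frame, and interior points to interior points. The move $A$ sends $\gamma$ to an interior point and $\alpha$ to the new $\gamma$. After two such moves, both endpoints have gone to the interior. Thus $\chi([\alpha,\gamma])\subset(\alpha,\gamma)$.

On $(\alpha,\gamma)$, the map $\chi$ is a diffeomorphism with positive Schwarzian derivative. Such a map does not expand the hyperbolic metric, measured in its domain and its image \cite[Chapter~IV]{dMvS}. So $\chi$ is a uniform contraction of the hyperbolic metric of $(\alpha,\gamma)$. It fixes $\beta$. Hence $\beta$ is repelling for $F$, and $\chi^N\to\beta$ on $(\alpha,\gamma)$.

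\emph{Accessibility.} In each fibre we choose an interval $K_j$ that has the critical value $a_{j-1}$ as an endpoint:
\begin{itemize}
\item before a move $U$ or $D$, take the interval spanned by the frame;
\item before a move $A$, take $[\omega,\gamma]$;
\item after the first pull-back of a move $A$, take $[-\hat\alpha,\hat\omega]$;
\item after each of the next $k-1$ pull-backs, take the image of the previous interval under $y\mapsto\hat y$.
\end{itemize}
In the first three cases, the critical point lies in the interior of $K_j$. In the last case, $j-1$ is linked. At each pull-back, one branch maps $\operatorname{int}K_{j+1}$ into $\operatorname{int}K_j$. It is $y\mapsto-\hat y$ at the last pull-back of a move $A$, and $y\mapsto\hat y$ at all the others.

So for free $j$, we can pull $c_{j+1}$ back to $\operatorname{int}K_0=(\alpha,\gamma)$, and then apply $\chi$ indefinitely. This backward orbit never meets a critical value, so it contains no further critical point. Finally, every orbit in this proof is specified by branches that do not depend on $\tau$, which gives the last claim.
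\end{proof}

\subsection{Weights on the critical orbits}\label{subsec:weights}

We now carry out the count of \cite{DSvS} in this setting.

\begin{proposition}\label{prop:indep}
Let $f$ be the map of Lemma~\ref{lem:realise}. If $\Theta'(\tau)\ne1$, then its dynamical vectors are linearly independent.
\end{proposition}

\begin{proof}
Suppose that $\sum_jz_jC_j=0$. For free $j$ and $t\ge0$, put the weight $z_j/Df^t(a_j)$ at the point $f^t(a_j)$. For linked $j$, put the weight $z_j$ at $c_{j+1}$. Let $\mu_i$ be the resulting finitely supported signed measure on $X_i$. The linear relation says that every $\mu_i$ has total mass zero.

A weight at a non-critical point $x$ is carried to $f(x)$ and divided by $Df(x)$. A weight at a critical point is not carried on. The only new weight in $X_{i+1}$ is the one at $a_i$. Therefore, for every function $Y$ on $X_{i+1}$,
\begin{equation}\label{eq:count}
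\int Y\,d\mu_{i+1}=z_iY(a_i)+\int_{x\ne0}\frac{Y(f_i(x))}{f_i'(x)}\,d\mu_i(x).
\end{equation}
Apply this to $Y-Y(a_i)$. Since $\mu_{i+1}$ has mass zero, we obtain
\begin{equation}\label{eq:inv}
\int Y\,d\mu_{i+1}=\int f_i^*Y\,d\mu_i,\qquad\text{where }
f_i^*Y(x)=\frac{Y(f_i(x))-Y(a_i)}{f_i'(x)},\quad f_i^*Y(0)=0 .
\end{equation}

For $Y(y)=y$ we have $f_i^*Y(x)=x/\ell$. Going once around the fibres multiplies the first moment by $\ell^{-n}$, so the first moment of $\mu_0$ is zero. As $\mu_0$ is supported on $P$, it is a linear functional on the infinitesimal motions of this frame. We have shown that it vanishes on translations and dilations. Hence $\mu_0=c\,d\tau$ for some $c\in\R$.

The operator $f_i^*$ is the derivative of the $i$-th pull-back, in which the points and the critical value move with velocity $Y$. So $n$ applications of \eqref{eq:inv} give $\mu_0=\mu_0\circ D\widehat\Theta(P)$. This reads $c=c\,\Theta'(\tau)$, and thus $\mu_0=0$.

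Finally, if $\mu_i=0$, then $\mu_{i+1}=z_i\delta_{a_i}$ by \eqref{eq:count}. This measure has mass zero, so $z_i=0$ and $\mu_{i+1}=0$. By induction, all the $z_i$ vanish.
\end{proof}

\subsection{The action on shapes}\label{subsec:shapes}

By \eqref{eq:A}, $A$ is a decreasing diffeomorphism of $(0,1)$. Let $\tau_*$ be its fixed point. The next lemma is the only place where the constant $4/3$ matters.

\begin{lemma}[Instability]\label{lem:unstable}
If $1<\ell\le4/3$ and $k$ is large, then $A'(\tau_*)<-1$.
\end{lemma}

\begin{proof}
As $p\to0$, the map $A$ converges in $C^1$ on compact sets to
\[
A_0(\tau)=H(\sigma),\qquad H(\sigma)=\frac{\log w}{\log(1-w)}.
\]
It is enough to prove the inequality for $A_0$. Its fixed point is given by $L(\sigma)=\ell$, and its multiplier there is $-E(\sigma)/\ell$, where
\[
L(\sigma)=\frac{\log H(\sigma)}{\log\sigma},\qquad
E(\sigma)=-\frac{\sigma H'(\sigma)}{H(\sigma)}=\frac\sigma2\left(\frac1{w|\log w|}+\frac1{(1-w)|\log(1-w)|}\right).
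\]
The function $L$ is increasing, because $H$ decreases from $1$ to $0$. The function $E$ is increasing for $\sigma\ge1/3$, because then $1-w<1/e<w$, and $x|\log x|$ has its maximum at $1/e$. Direct evaluation gives the following strict bounds:
\[
\begin{array}{c|cccccc}
\sigma&1/3&0.36&0.375&0.385&0.39&0.396\\\hline
L(\sigma)<&1&1.07&1.16&1.23&1.26&1.30\\
E(\sigma)>&1.07&1.17&1.24&1.28&1.30&1.335
\end{array}
\]
Take the last column whose entry in the middle row is less than $\ell$. The solution of $L(\sigma)=\ell$ lies to the right of the value of $\sigma$ in that column. So $E$ at the solution exceeds the bottom entry of that column, which is at least $\ell$.
\end{proof}

Fix such a $k$. By \eqref{eq:A}, we have $1-A(\tau)\asymp\tau^{1/\ell}$ as $\tau\to0$, and $A(\tau)\asymp1-\tau$ as $\tau\to1$. Hence $A^2(\tau)>\tau$ near $0$, whereas $A^2(\tau)<\tau$ just below $\tau_*$. Let $\tau_-$ be the largest fixed point of $A^2$ in $(0,\tau_*)$, and let $\tau_+=A(\tau_-)$. Under $A^2$, the interval $\Omega_-=(\tau_-,\tau_*)$ is attracted to $\tau_-$, and $\Omega_+=(\tau_*,\tau_+)$ is attracted to $\tau_+$.

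Let $R_m(\tau)$ be the shape after steps (1) and (2) of the construction, so that $\Theta=W\circ R_m$.

\begin{lemma}[Two limits]\label{lem:limits}
There are constants $0<\rho_-<\rho_+<1$ such that $R_m\to\rho_\pm$ in $C^1$ on compact subintervals of $\Omega_\pm$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Put $\tau_i=A^i(\tau)$, $u_0=0$ and $u_{i+1}=S(\tau_i,u_i)$. Then $R_m=\tau_{2m}e^{-u_{2m}}$. A compact subinterval of $\Omega_\pm$ meets finitely many fundamental domains of $A^2$, so its iterates have summable lengths. By bounded distortion, $d\tau_i/d\tau\to0$ uniformly on it.

By \eqref{eq:A}, we have $0<\partial_uS<p<1$, while $\partial_\tau S$ is negative and depends only on $\tau$. Hence $du_i/d\tau\to0$ and $u_{2m}\to u_\pm$ uniformly, where $u_\pm$ is the unique solution of
\[
u_+=S(\tau_-,u_-),\qquad u_-=S(\tau_+,u_+).
\]
If $u_-\ge u_+$, then $S(\tau_-,u_-)>S(\tau_+,u_+)$, that is, $u_+>u_-$. This is absurd, so $u_-<u_+$. Let $w_-<w_+$ be the values of $w$ at $\tau_-$ and $\tau_+$. The limits of $R_m$ are
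\[
\rho_-=\tau_-e^{-u_-}=\frac{1-w_+^p}{1+q(u_+)},\qquad
\rho_+=\tau_+e^{-u_+}=\frac{1-w_-^p}{1+q(u_-)}.
\]
The second fraction has the larger numerator and the smaller denominator.
\end{proof}

\begin{lemma}[Steering]\label{lem:steer}
There is a word $W$, containing both $U$ and $D$, with $W(\rho_-)\in\Omega_-$ and $W(\rho_+)\in\Omega_+$.
\end{lemma}

\begin{proof}
Both moves are increasing diffeomorphisms of $(0,1)$, and $D(\tau)<\tau<U(\tau)$. Let $J=(\rho_-,\rho_+)$. It suffices to find words $W$ for which $W(J)$ contains $\tau_*$ and is arbitrarily short.

The map $D$ is analytic at $0$, with multiplier $1/(2\ell)$. Its Koenigs function $\Phi=\lim_i(2\ell)^iD^i$ is a homeomorphism from $(0,1)$ onto $(0,\infty)$, and $\Phi(\tau)/\tau\to1$ as $\tau\to0$. We use the coordinate $x=-\log\Phi(\tau)/\log(2\ell)$. Since $U(\tau)\sim2\tau^{1/\ell}$ as $\tau\to0$, there are constants $b_i$ such that
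\[
D(x)=x+1,\qquad U^i(x)=\ell^{-i}x+b_i+o(1)\quad\text{as }x\to+\infty .
\]

Let $|J|$ be the length of $J$ in this coordinate. We claim that, for some $i\ge1$, every tail of the sequence $(r\ell^{-i})_{r\ge1}$ meets every open arc of length $|J|\ell^{-i}/2$ in $\R/\Z$. If $\ell$ is irrational, take $i=1$. Otherwise write $\ell=\ell_1/\ell_2$ in lowest terms, with $\ell_2\ge2$. The sequence then runs periodically through all multiples of $\ell_1^{-i}=\ell_2^{-i}\ell^{-i}$, and any large $i$ will do.

For large $r$, the interval $U^iD^r(J)$ contains the middle half of $\ell^{-i}(J+r)+b_i$. By the claim and compactness, finitely many of the open intervals $U^iD^r(J)$ cover $\R$ modulo $1$. The points $U^{-j}(\tau_*)$ tend to $x=+\infty$. So for every large $j$ there are $r'\ge0$, and $r$ in a fixed finite set, such that
\[
U^{-j}(\tau_*)\in D^{r'}U^iD^r(J).
\]
These intervals have bounded length in the coordinate $x$, and hence also in the coordinate $\log\tau$. In the latter coordinate, $U$ has derivative $1/(\ell(1+\sigma))<1/\ell$. Therefore the words $W=U^jD^{r'}U^iD^r$, with $j\to\infty$, have the required property.
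\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:end}

\begin{proof}
Choose $k$ by Lemma~\ref{lem:unstable} and $W$ by Lemma~\ref{lem:steer}. Let $Z_\pm\subset\Omega_\pm$ be closed intervals with $W(\rho_\pm)$ in their interiors. By Lemma~\ref{lem:limits}, for large $m$ the map $\Theta=W\circ R_m$ sends each of $Z_-$ and $Z_+$ into itself, with $|\Theta'|<1$ on both. Fix such an $m$; this also fixes $n$. Then $\Theta$ has a fixed point in each of the two intervals.

Let $f^-$ and $f^+$ be the standard maps that Lemma~\ref{lem:realise} associates to these fixed points. That lemma gives (1) and (2). It also gives (3), because $Z_-$ and $Z_+$ are disjoint. Proposition~\ref{prop:indep} gives (4).
\end{proof}

\end{document}
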